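# Quasi-polynomial hitting sets for multilinear circuits of depth three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit hitting sets of size $n^{O(\log k)}$ for $n$-variate multilinear depth-3 circuits of top fan-in $k$, and of size $2^{\mathrm{polylog}(s)}$ for multilinear depth-4 circuits of size $s$. The results hold in every characteristic. There is no restriction on the top fan-in or on how the product gates partition the variables. The best previous deterministic identity tests for these classes took subexponential time.

## 1. Introduction

A *multilinear depth-4 circuit* is an expression

$$f=\sum_{i=1}^k\prod_j Q_{ij},$$

where the $Q_{ij}\in\mathbb F[x_1,\dots,x_n]$ are multilinear and, for each $i$, the factors $Q_{i1},Q_{i2},\dots$ use disjoint sets of variables. If the circuit has size $s$, then $n,k\le s$ and each factor has at most $s$ monomials. These are the only consequences of the size bound that we use. If all factors have degree at most one, the expression is a *multilinear depth-3 circuit*. The number $k$ is the *top fan-in*.

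A *hitting set* for a class of polynomials contains, for each nonzero $f$ in the class, a point where $f$ does not vanish. An explicit hitting set gives a deterministic black-box identity test.

### Previous results

Exponential lower bounds for multilinear depth-3 circuits go back to Nisan and Wigderson [NW97]. Identity testing has lagged far behind, because different product gates may partition the variables differently.

| Multilinear circuit class | Hitting set size | Source |
|---|---|---|
| depth 3 | $n^{O(k)}$ | [SS12] |
| depth 4 | $s^{O(k^3)}$ | [SV18] |
| depth 3, one partition | quasi-polynomial | [ASS13, FS13] |
| depth 3, $c$ partitions | $(nk)^{O(c2^c\log(nk))}$ | [GKST15] |
| depth 3 and 4, size $\mathrm{poly}(n)$ | $\exp(\tilde O(n^{2/3}))$ | [OSV15] |
| constant depth, size $\mathrm{poly}(n)$, characteristic 0 | $\exp(n^\varepsilon)$ for every fixed $\varepsilon>0$ | [LST21] with [CKS19]; [AF22] |

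The first and last rows do not need multilinearity. See [KST26] for a recent account of small-depth identity testing.

Hitting sets for read-once oblivious branching programs do not settle the problem, since a multilinear depth-3 circuit can require exponential width in every variable order [KNS16]. Nor do the recent polynomial-size hitting sets for polynomials with few partial derivatives [B+26], since the derivatives of $x_1\cdots x_n$ already span $2^n$ dimensions. To my knowledge, no deterministic quasi-polynomial test was known for multilinear depth-3 circuits, even in the white-box model.

### New results

Let $\mathbb F$ be any field and let $n,k,s\ge2$. As usual, if $\mathbb F$ is too small, the points lie in an extension field. *Explicit* means deterministically constructible in time polynomial in the stated size bound. Logarithms are to base 2.

**Theorem 1.** Multilinear depth-3 circuits with $n$ variables and top fan-in $k$ have an explicit hitting set of size $n^{O(\log k)}$.

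**Theorem 2.** Let $t\ge1$. Sums of $k$ products of variable-disjoint multilinear polynomials, each of degree at most $t$, have an explicit hitting set of size $n^{O((t+\log k)\,t^2\log^{12}k)}$.

**Theorem 3.** Multilinear depth-4 circuits of size $s$ have an explicit hitting set of size $2^{O(\log^{17}s)}$.

The exponents in Theorems 2 and 3 are not optimized.

### Method and credit

The starting point is the method that Saptharishi and Tengse [ST17], following [AGKS15, GKST15], use for circuits with few parse trees. It has two ingredients:

1. Stack several weight assignments, each separating only a short list of monomials.
2. Use a linear dependency among coefficient polynomials to annihilate a summand.

In those papers, summands are annihilated one shape at a time, and each step squares the width of the others. The exponent therefore grows exponentially with the number of shapes.

Here we take the dependency over the *field of rational functions in the remaining variables*. One dependency on $O(\log k)$ variables then annihilates all summands at once. The work is to modify it so that it does not annihilate $f$.

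A first weight assignment makes the heaviest monomials of $f$ pairwise far apart. If these monomials shatter a large set, their distance lets us carry out the modification, which is a contradiction. So they have small VC dimension and are few in number, and a second weight assignment isolates one of them.

Several other ideas are borrowed. Using weights to remove all short differences is in the spirit of [FGT16]. Leading monomials are used for identity testing in [For15]. Counting products with a few factors omitted comes from [NW97, KNS16]. Simplifying multilinear circuits by derivatives and hashing appears in [OSV15].

## 2. Two rounds of weights

We identify a set $M\subseteq[n]$ with its indicator vector and with the monomial $x^M=\prod_{u\in M}x_u$.

A *term* is a product $T=\prod_XQ_X$, where $X$ ranges over the *blocks* of a partition of $[n]$ and $Q_X$ is a multilinear polynomial in the variables of $X$. Unused variables can be made singleton blocks with factor 1. Let $\mathcal C(k,t)$ be the class of sums of at most $k$ terms whose factors have degree at most $t$. Depth 3 is the case $t=1$.

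For $R\subseteq[n]$, let $\theta_R$ be the linear operator on multilinear polynomials that deletes every monomial not containing $R$. Then $\theta_{R\cup R'}=\theta_R\theta_{R'}$, and

$$\theta_RT=\prod_X\theta_{R\cap X}Q_X. \tag{1}$$

Thus $\theta_R$ preserves $\mathcal C(k,t)$ and the partitions. If the factors of $T$ have degree at most $t$ and some block contains more than $t$ elements of $R$, then $\theta_RT=0$.

For $w\in\mathbb Z^n$ and $f\ne0$, let $\mathrm{Top}_w(f)$ be the family of monomials $M$ of $f$ that maximize $w(M)=\sum_{u\in M}w_u$.

A set family *shatters* $U$ if every subset of $U$ equals $M\cap U$ for some member $M$. The Sauer–Shelah lemma [Sau72, She72] says that a family of subsets of $[n]$ shattering no set of size $H$ has at most $\sum_{j<H}\binom nj\le(n+1)^H$ members.

**Definition.** A family is *$\Delta$-separated* if $|M\setminus M'|>\Delta$ for all ordered pairs of distinct members. A nonzero multilinear polynomial $f$ is *$(\Delta,H)$-tame* if, for every $w\in\mathbb Z^n$ such that $\mathrm{Top}_w(f)$ is $\Delta$-separated, $\mathrm{Top}_w(f)$ shatters no set of size $H$.

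**Lemma 4.** For $n,\Delta,H\ge1$, the $(\Delta,H)$-tame polynomials in $n$ variables have an explicit hitting set of size $(2n)^{O(\Delta+H)}$.

*Proof.* We use the standard weights $w^{(p)}_u=2^{u-1}\bmod p$, for $p$ prime [AB03, AGKS15].

If $d\in\{-1,0,1\}^n$ is nonzero, then $\sum_ud_u2^{u-1}$ is a nonzero integer of absolute value below $2^n$. It has fewer than $n$ prime divisors. Hence, for any $N$ such vectors $d$, one of the first $nN$ primes satisfies $w^{(p)}\cdot d\ne0$ for all of them.

Take $N=(2n+1)^{2\Delta}+(n+1)^{2H}$. Let $\mathcal P$ be the set of the first $nN$ primes, and put $K=1+n\max\mathcal P$. Then $0\le w^{(p)}(M)<K$ for all $p\in\mathcal P$ and all $M$.

Let $f$ be tame. Choose $p\in\mathcal P$ that works for all $d$ with at most $2\Delta$ nonzero entries, and set $w=K\mathbf 1+w^{(p)}$. Distinct members $M,M'$ of $\mathrm{Top}_w(f)$ have the same size and the same $w^{(p)}$-weight. So $|M\triangle M'|>2\Delta$, and therefore $|M\setminus M'|>\Delta$. By tameness and Sauer–Shelah, $\mathrm{Top}_w(f)$ has at most $(n+1)^H$ members.

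Choose $p'\in\mathcal P$ that works for all their differences. Then

$$\omega=K^2\mathbf 1+Kw^{(p)}+w^{(p')}$$

has a unique maximizer among the monomials of $f$. So $f(\tau^{\omega_1},\dots,\tau^{\omega_n})$ is a nonzero polynomial in $\tau$, of degree less than $(n+1)K^2$.

The hitting set consists of the points $(\tau^{\omega_1},\dots,\tau^{\omega_n})$ for all $p,p'\in\mathcal P$ and for $(n+1)K^2$ distinct field elements $\tau$. Since the $j$-th prime is $j^{O(1)}$, it has the stated size. ∎

### Leading monomials

Given $w$, order exponent vectors first by $w$-weight and then lexicographically. This total order $\prec$ is compatible with addition. The *leading exponent* of a nonzero polynomial is its largest exponent vector.

Suppose $\mathrm{Top}_w(f)$ shatters $U$. Write $y$ for the variables outside $U$, and expand

$$f=\sum_{z\subseteq U}x^zf_z(y).$$

Every $f_z$ is nonzero. Let $L(z)\subseteq[n]\setminus U$ be its leading exponent. Some member of $\mathrm{Top}_w(f)$ meets $U$ exactly in $z$, and $L(z)$ has maximum weight in $f_z$. Hence

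$$z\cup L(z)\in\mathrm{Top}_w(f)\qquad\text{for every }z\subseteq U. \tag{2}$$

### Annihilators

For $A\subseteq U$, a vector $\gamma=(\gamma_a)_{a\subseteq A}$ of polynomials in $\mathbb F[y]$ acts as an $\mathbb F[y]$-linear functional:

$$\gamma\Big(\sum_{a\subseteq A}x^ag_a(y)\Big)=\sum_{a\subseteq A}\gamma_ag_a.$$

Any collection of fewer than $2^{|A|}$ polynomials of this form is annihilated by a common nonzero $\gamma$. To find one, solve the homogeneous linear system over $\mathbb F(y)$ and clear denominators. The $\gamma_a$ need not be multilinear. They appear only in the analysis.

## 3. Depth three

**Proposition 5.** Let $r=50\lceil\log(4k)\rceil$. Every nonzero $f\in\mathcal C(k,1)$ is $(17r,r)$-tame.

Together with Lemma 4, this proves Theorem 1.

*Proof.* Let $f=\sum_iT_i$. Suppose that $\mathrm{Top}_w(f)$ is $17r$-separated and shatters a set $U$ of size $r$.

**The annihilator.** Let $X_{i1},\dots,X_{im_i}$ be the blocks of $T_i$ that meet $U$, so $m_i\le r$. Let $\ell_{i1},\dots,\ell_{im_i}$ be their factors. Consider all products

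$$\prod_{j\in[m_i]\setminus J}\ell_{ij},\qquad J\subseteq[m_i],\quad |J|\le r/4, \tag{3}$$

over all $i$. Their number is at most

$$k\sum_{j\le r/4}\binom rj\le k\,3^{r/4}(4/3)^r\le k\,(1.8)^r<2^r.$$

Choose a nonzero $\gamma=(\gamma_z)_{z\subseteq U}$ annihilating all of them. For $\gamma_z\ne0$, let $\eta(z)$ be its leading exponent. Among these $z$, choose $z^*$ maximizing $\eta(z)+L(z)$, and write $L^*=L(z^*)$.

**A random restriction of the support.** Form $R\subseteq L^*$ by including each element independently with probability $1/16$.

Call $i$ *bad* if no $X_{ij}$ contains two elements of $R$ and more than $r/4$ of them contain one. If $i$ is not bad, then (1) shows that $\theta_RT_i$ is zero or an $\mathbb F[y]$-multiple of a product (3). In either case $\gamma(\theta_RT_i)=0$.

Fix $i$. Define independent random variables

$$Y_j=\begin{cases}1&\text{if }|R\cap X_{ij}|=0,\\ 5/4&\text{if }|R\cap X_{ij}|=1,\\ 0&\text{otherwise.}\end{cases}$$

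With $m=|L^*\cap X_{ij}|$, we have

$$\mathbb E\,Y_j=\Big(\frac{15}{16}\Big)^m\Big(1+\frac m{12}\Big)\le e^{-m/16}\Big(1+\frac m{12}\Big)\le\frac43e^{-1/4}<1.04,$$

because $e^{-m/16}(1+m/12)$ is maximized at $m=4$.

If $i$ is bad, then $\prod_jY_j\ge(5/4)^{r/4}\ge1.056^r$. Markov's inequality and $0.985^{50}<1/2$ give

$$\Pr[i\text{ is bad}]\le(1.04/1.056)^r\le0.985^r\le\frac1{4k}.$$

Next let $z\ne z^*$. By (2) and separation, $|L^*\setminus L(z)|>16r$. Hence

$$\Pr[R\subseteq L(z)]\le(15/16)^{16r}\le e^{-r}.$$

Since $1/4+(2/e)^r<1$, we can fix $R\subseteq L^*$ such that no $i$ is bad and $R\not\subseteq L(z)$ for every $z\ne z^*$.

**The contradiction.** Since no $i$ is bad,

$$0=\gamma(\theta_Rf)=\sum_{z\subseteq U}\gamma_z\,\theta_Rf_z.$$

The operator $\theta_R$ keeps the leading monomial of $f_{z^*}$. So the summand for $z^*$ has leading exponent $\eta(z^*)+L^*$.

For every other $z$, the operator deletes the leading monomial of $f_z$. If $\gamma_z\ne0$, all exponents in that summand are therefore strictly below $\eta(z)+L(z)$, which is at most $\eta(z^*)+L^*$. So the sum is nonzero, a contradiction. ∎

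## 4. Factors of low degree

When $t$ is large, a block can meet $R$ many times without its factor vanishing, and the estimate above deteriorates. We instead use many annihilators, and we delete monomials from the annihilators as well as from $f$.

Set

$$r=\lceil\log(k+1)\rceil,\qquad \sigma=3(t+r+2),\qquad \varepsilon=\frac1{4r},\qquad q=8r^2t,$$

$$b=160r^4t,\qquad c=rb,\qquad h=rc,\qquad \Delta=h+2cq,\qquad H=2\sigma h^2.$$

Note that $k<2^r$, that $\sigma\le12rt$, and that $\Delta+H=O((t+r)t^2r^{12})$.

**Proposition 6.** Let $f\in\mathcal C(k,t)$ be nonzero and let $w\in\mathbb Z^n$. If $|M\triangle M'|>\Delta$ for all distinct $M,M'\in\mathrm{Top}_w(f)$, then $\mathrm{Top}_w(f)$ shatters no set of size $H$.

In particular, $f$ is $(\Delta,H)$-tame, so Lemma 4 gives Theorem 2.

For the proof, write $f=\sum_iT_i$ and suppose that $\mathrm{Top}_w(f)$ shatters a set $U_0$ of size $H$. We will construct a linear operator that annihilates every $T_i$ but not $f$.

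### 4.1 Thinning the shattered set

Choose $R_0\subseteq U_0$ uniformly at random. Suppose a term has a block with at least $\sigma$ elements of $U_0$. Fix $\sigma$ of these elements, and let $N$ count those that lie in $R_0$. Then

$$\Pr[N\le t]\le2^t\,\mathbb E\,2^{-N}=2^t(3/4)^\sigma\le2^{-r-2}.$$

So, with probability more than $3/4$, the operator $\theta_{R_0}$ kills every such term. Also $|R_0|\le H/2$ with probability at least $1/2$. Fix $R_0$ with both properties, and put $m=|U_0\setminus R_0|\ge\sigma h^2$.

Now choose a uniformly random $h$-element set $U\subseteq U_0\setminus R_0$. In a surviving term, at most $\sigma m/2$ pairs of elements of $U_0\setminus R_0$ share a block. If $r$ blocks each contain two elements of $U$, then $U$ contains $r$ disjoint such pairs. This has probability at most

$$(\sigma m/2)^r(h/m)^{2r}\le2^{-r}.$$

Since $k<2^r$, we can fix $U$ so that this happens for no surviving term.

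Replace $f$ by $\theta_{R_0}f$ and discard the killed terms. The new family $\mathrm{Top}_w(f)$ consists of the old members that contain $R_0$. It still satisfies the distance hypothesis, and it shatters $U$. Moreover:

> (∗) In each term, fewer than $r\sigma$ elements of $U$ share their block with another element of $U$.

From now on, $y$, $f_z$ and $L(z)$ refer to this $f$ and this $U$.

### 4.2 Annihilators and filters

Partition $U$ into *groups* $A_1,\dots,A_c$ of size $r$. For $z\subseteq U$, write $z_l=z\cap A_l$.

Let $X_{il}$ be the union of the at most $r$ blocks of $T_i$ that meet $A_l$. Let $G_{il}$ be the product of their factors. By (1),

$$|R'\cap X_{il}|>rt\quad\Longrightarrow\quad\theta_{R'}T_i=0. \tag{4}$$

Call $l$ *clean for $i$* if $X_{il}\cap U=A_l$. By (∗), fewer than $r\sigma$ groups are unclean for $i$. For fixed $i$, the sets $X_{il}$ with $l$ clean are pairwise disjoint.

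If $l$ is clean for $i$, then $G_{il}$ involves only $y$ and the variables of $A_l$. Since $k<2^r$, for each $l$ there is a nonzero $\gamma_l=(\gamma_{l,a})_{a\subseteq A_l}$ such that

$$\gamma_l(G_{il})=0\qquad\text{whenever $l$ is clean for $i$.}$$

For $\gamma_{l,a}\ne0$, let $\eta_l(a)$ be its leading exponent. For each $z\subseteq U$ with all $\gamma_{l,z_l}\ne0$, put

$$E(z)=L(z)+\sum_{l=1}^c\eta_l(z_l).$$

Let $E^*$ be the maximum of these vectors, and let $\mathcal S_0\ne\emptyset$ be the set of maximizers.

A *configuration* consists of a set $R\subseteq[n]\setminus U$ and, for each $l$, a *filter* $(P_l,\pi_l)$ with $P_l\subseteq[n]\setminus U$ and $\pi_l\in\mathbb N^{P_l}$.

Obtain $\tilde\gamma_{l,a}$ from $\gamma_{l,a}$ by keeping only the monomials whose exponent restricted to $P_l$ equals $\pi_l$. Let $\Gamma$ be the functional with entries $\Gamma_z=\prod_l\tilde\gamma_{l,z_l}$. Finally, define

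$$\mathcal S=\{z\in\mathcal S_0:\ R\subseteq L(z)\ \text{ and }\ \eta_l(z_l)|_{P_l}=\pi_l\text{ for all }l\}.$$

**Claim A.** If $|\mathcal S|=1$, then $\Gamma(\theta_Rf)\ne0$.

*Proof.* Expand

$$\Gamma(\theta_Rf)=\sum_z\Big(\prod_l\tilde\gamma_{l,z_l}\Big)\theta_Rf_z.$$

Consider a product of one monomial from each $\gamma_{l,z_l}$ and one from $f_z$. It has exponent $E^*$ exactly when $z\in\mathcal S_0$ and all the chosen monomials are leading. These leading monomials all survive the deletions exactly when $z\in\mathcal S$. So the coefficient of $y^{E^*}$ is a single product of nonzero field elements. ∎

**Claim B.** If some $l$ is clean for $i$ and satisfies $X_{il}\cap(R\cup P_l)=\emptyset$, then $\Gamma(\theta_RT_i)=0$.

*Proof.* The polynomial $G_{il}$ involves no variable of $P_l$. So $\tilde\gamma_l(G_{il})$ is the part of $\gamma_l(G_{il})=0$ whose exponent on $P_l$ is $\pi_l$, and it vanishes.

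Since $R$ misses $X_{il}$, we have $\theta_RT_i=G_{il}G'$, where $G'$ involves no variable of $A_l$. Also, $G_{il}$ involves no variable of $U\setminus A_l$. By the product form of $\Gamma$, the polynomial $\Gamma(\theta_RT_i)$ has $\tilde\gamma_l(G_{il})$ as a factor. ∎

### 4.3 Building the configuration

Start with $R$ and all $P_l$ empty, so that $\mathcal S=\mathcal S_0$. All groups are initially *unused*. Keep a pool $\mathcal T$ of term indices, initially all of them. The set $\mathcal S$ will only shrink and will never become empty.

While $\mathcal T\ne\emptyset$, perform Move 1 if possible, and otherwise Move 2.

**Move 1.** Suppose there are $z\in\mathcal S$ and $R'\subseteq L(z)$ with $|R'|\le q$ such that $\theta_{R'}T_i=0$ for at least $\varepsilon|\mathcal T|/2$ indices $i\in\mathcal T$. Add $R'$ to $R$ and remove these indices from $\mathcal T$. The element $z$ stays in $\mathcal S$.

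**Move 2.** Take $b$ unused groups and mark them used. For each such $l$, define its set of *heavy* variables:

$$Z_l=\{u\notin U:\ u\in X_{il}\text{ for at least }\varepsilon|\mathcal T|\text{ indices }i\in\mathcal T\}.$$

Because Move 1 is unavailable,

$$|L(z)\cap Z_l|<q\qquad\text{for every }z\in\mathcal S. \tag{5}$$

To see this, suppose $R'\subseteq L(z)\cap Z_l$ has size $q$. The average of $|R'\cap X_{il}|$ over $i\in\mathcal T$ is at least $\varepsilon q$. Let $\rho$ be the fraction of indices for which $|R'\cap X_{il}|>rt$. Then $\varepsilon q\le\rho q+rt$. Since $rt=\varepsilon q/2$, we get $\rho\ge\varepsilon/2$. By (4), Move 1 would be available.

Now process the $b$ groups in turn. For group $l$, repeat the following step as long as some $u\notin U\cup Z_l$ makes the coordinate $\eta_l(z_l)_u$ nonconstant on $\mathcal S$:

> Partition the set $\{z_l:z\in\mathcal S\}$ by the value of this coordinate, and choose a smallest nonempty class. Add $u$ to $P_l$, and let $\pi_l(u)$ be the value on that class.

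Each step at least halves the set $\{z_l:z\in\mathcal S\}$ and leaves it nonempty. So there are at most $r$ steps. When they end,

$$|P_l|\le r,\qquad P_l\cap Z_l=\emptyset,\qquad \eta_l(z_l)\text{ and }\eta_l(z'_l)\text{ agree outside }Z_l\text{ for all }z,z'\in\mathcal S. \tag{6}$$

No element of $P_l$ is heavy. Hence at most $br\varepsilon|\mathcal T|=b|\mathcal T|/4$ pairs $(i,l)$, with $i\in\mathcal T$ and $l$ among these $b$ groups, have $P_l\cap X_{il}\ne\emptyset$. So at least half of the indices $i\in\mathcal T$ satisfy

$$P_l\cap X_{il}=\emptyset\quad\text{for at least $b/2$ of these groups }l. \tag{7}$$

Remove those indices from $\mathcal T$. This ends Move 2. The filters of these groups are never changed again. Properties (5) and (6) persist because $\mathcal S$ only shrinks.

**Counting the moves.** Move 2 at least halves the pool, so it occurs at most $r$ times. Thus the $c=rb$ groups suffice.

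Move 1 multiplies the pool size by at most $1-1/(8r)$. Since $ke^{-r}<1$, it occurs at most $8r^2$ times. At the end, therefore,

$$|R|\le8r^2q=64r^4t.$$

**Unused groups.** Once the pool is empty, pick any $z^\circ\in\mathcal S$. For every unused group, set $P_l=[n]\setminus U$, $\pi_l=\eta_l(z^\circ_l)$ and $Z_l=\emptyset$. Then $z^\circ$ stays in $\mathcal S$. Now (5) and the last assertion of (6) hold for every group.

### 4.4 The contradiction

**Every term is annihilated.** If $i$ was removed by Move 1, then $\theta_RT_i=0$.

If $i$ was removed by Move 2, then (7) gives at least $80r^4t$ groups with $P_l\cap X_{il}=\emptyset$. Fewer than $r\sigma\le12r^4t$ of them are unclean for $i$. The clean ones have disjoint sets $X_{il}$, so at most $64r^4t$ of those sets meet $R$. At least one group remains, and Claim B applies.

Summing over $i$ gives $\Gamma(\theta_Rf)=0$.

**The set $\mathcal S$ is a singleton.** Let $z,z'\in\mathcal S$. Since $E(z)=E(z')$,

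$$L(z)-L(z')=\sum_l\big(\eta_l(z'_l)-\eta_l(z_l)\big).$$

By (6), this vector is supported on $Z=\bigcup_lZ_l$. By (5),

$$|L(z)\triangle L(z')|\le|L(z)\cap Z|+|L(z')\cap Z|\le2cq.$$

So $z\cup L(z)$ and $z'\cup L(z')$ are at Hamming distance at most $h+2cq=\Delta$. Both belong to $\mathrm{Top}_w(f)$ by (2), so they are equal. Hence $z=z'$.

Claim A now gives $\Gamma(\theta_Rf)\ne0$. This contradiction proves Proposition 6. ∎

## 5. Depth four

We reduce sparse factors to low-degree factors, fixing a constant fraction of the variables at a time. Enlarge $\mathbb F$ at the outset if Lemma 4 requires it.

For a set $V$ of at most $s$ variables, let $\mathcal D_s(V)$ be the class of sums of at most $s$ terms on $V$ whose factors have at most $s$ monomials each. Substituting constants for the variables of $B\subseteq V$ maps $\mathcal D_s(V)$ into $\mathcal D_s(V\setminus B)$. Here $\mathcal D_s(\emptyset)$ is the set of constants.

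Put $t=\lceil3\log s\rceil+1$. Let $\Delta$ and $H$ be the parameters of Section 4 for this $t$ and $k=s$. Then $\Delta+H=O(\log^{15}s)$.

We use a standard $(t+1)$-wise independent family. Identify the variables with distinct elements of $\mathrm{GF}(2^d)$, where $d=\lceil\log s\rceil$. For each polynomial $\varphi$ of degree at most $t$ over that field, put

$$B_\varphi=\{u\in V:\text{ the first bit of }\varphi(u)\text{ is }0\}.$$

For uniformly random $\varphi$, the events $u\in B_\varphi$ have probability $1/2$ and are $(t+1)$-wise independent. Let $\mathcal B(V)$ consist of the sets $B_\varphi$ of size at least $|V|/4$. It has at most $(2s)^{t+1}$ members.

**Lemma 7.** Let $V\ne\emptyset$, and let $f\in\mathcal D_s(V)$ be nonzero. There are $B\in\mathcal B(V)$ and a point $\alpha$ in the hitting set of Lemma 4, for the variables $B$ and parameters $(\Delta,H)$, such that $f|_{x_B=\alpha}\ne0$.

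*Proof.* Fix a monomial $M$ of $f$. For every term, every block $X$ of that term, and every monomial $\mu$ of its factor $Q_X$, form the set

$$D=\mu\triangle(M\cap X).$$

There are at most $s^3$ such sets. The probability that $B_\varphi$ contains one of size more than $t$ is at most $s^32^{-t-1}\le1/4$. By Markov's inequality applied to $|V\setminus B_\varphi|$, the probability that $|B_\varphi|<|V|/4$ is at most $2/3$. So some $B\in\mathcal B(V)$ contains none of the sets $D$ with $|D|>t$.

View $f$ as a polynomial in the variables of $V\setminus B$. Let $g\in\mathbb F[x_B]$ be the coefficient of $x^{M\setminus B}$. It is nonzero, since it contains the monomial $M\cap B$. It suffices to show that $g$ is $(\Delta,H)$-tame, because $g(\alpha)\ne0$ implies $f|_{x_B=\alpha}\ne0$.

Coefficient extraction acts separately on the factors of a term. It replaces $Q_X$ by a polynomial on $X\cap B$ whose monomials are the sets $\mu\cap B$ with $\mu\setminus B=(M\cap X)\setminus B$. For each such $\mu$, the corresponding set $D$ lies in $B$, so $|D|\le t$.

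Now apply the linear map

$$x^N\longmapsto x^{N\triangle(M\cap B)}\qquad(N\subseteq B),$$

and call the image $\bar g$. This map also acts separately on the factors of a term. In the factor on $X\cap B$, it sends $\mu\cap B$ to $D$. Hence $\bar g\in\mathcal C(s,t)$.

Given $w\in\mathbb Z^B$, let $\bar w$ be obtained by negating the coordinates in $M\cap B$. Then

$$\bar w\big(N\triangle(M\cap B)\big)=w(N)-w(M\cap B).$$

Thus $\mathrm{Top}_{\bar w}(\bar g)$ is the image of $\mathrm{Top}_w(g)$ under symmetric difference with $M\cap B$. This operation preserves Hamming distances and shattered sets.

If $\mathrm{Top}_w(g)$ is $\Delta$-separated, Proposition 6 therefore applies to $\bar g$ and $\bar w$. It shows that $\mathrm{Top}_w(g)$ shatters no set of size $H$. So $g$ is tame. ∎

**Proof of Theorem 3.** Define a set $\mathcal H(V)$ of assignments recursively. Let $\mathcal H(\emptyset)$ contain only the empty assignment. For $V\ne\emptyset$, let $\mathcal H(V)$ contain all assignments $(\alpha,\beta)$ such that:

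- $B\in\mathcal B(V)$;
- $\alpha$ lies in the hitting set of Lemma 4 on $B$, with parameters $(\Delta,H)$;
- $\beta\in\mathcal H(V\setminus B)$.

By Lemma 7 and induction, $\mathcal H(V)$ hits $\mathcal D_s(V)$.

Each level of the recursion fixes at least a quarter of the remaining variables, so there are $O(\log s)$ levels. Each level has at most

$$(2s)^{t+1}(2s)^{O(\Delta+H)}=2^{O(\log^{16}s)}$$

explicitly enumerable choices. Hence $\mathcal H([n])$ is explicit and has size $2^{O(\log^{17}s)}$. ∎

## 6. What remains open

These results do not give hitting sets of polynomial size, and they do not cover multilinear circuits of depth five or more. The obstacle at higher depth is (5). Its proof needs a factor to vanish once enough of its variables are required to be present, and a factor that is itself a depth-3 circuit need not do so.
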